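\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\LL{{\mathbb L}}
\def\cA{{\mathcal A}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cL{{\mathcal L}}
\def\cN{{\mathcal N}}
\def\cP{{\mathcal P}}
\def\e{\varepsilon}
\def\de{\delta}
\def\si{\sigma}
\def\vr{\varphi}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Hess}{Hess}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{MainCor}[MainThm]{Corollary}
\swapnumbers
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}

\title{Ma\~n\'e's conjecture in the $C^3$ topology in all dimensions.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be a $C^4$ Tonelli Lagrangian on a closed manifold of arbitrary dimension. We show that for a $C^3$ open and dense set of potentials $\phi$, the Ma\~n\'e set of $L+\phi$ is one hyperbolic periodic orbit or one hyperbolic singularity. Nothing is assumed about the Aubry set of $L$. The perturbation is the derivative of a concave functional of the minimizing measure.
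\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

Let $M$ be a closed connected manifold. A function $L:TM\to\R$ of class at least $C^2$ is a {\it Tonelli Lagrangian} if it is superlinear on the fibers and $\partial^2_{vv}L$ is positive definite. Its {\it critical value} $c(L)$ is the least $k$ such that $\int(L+k)\ge0$ along all closed curves. Write $\Phi(x,y)$ for the infimum of $\int(L+c(L))$ over curves from $x$ to $y$ of any duration.

A curve $\gamma:\R\to M$ is {\it semi-static} if each segment $\gamma|_{[s,t]}$ attains $\Phi(\gamma(s),\gamma(t))$. It is {\it static} if moreover $\Phi(\gamma(s),\gamma(t))+\Phi(\gamma(t),\gamma(s))=0$. The velocities of these curves form the {\it Ma\~n\'e set} $\cN(L)$ and the {\it Aubry set} $\cA(L)\subset\cN(L)$, respectively. A probability which is invariant under the Euler--Lagrange flow is {\it minimizing} if $\int L\,d\mu=-c(L)$.

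Ma\~n\'e \cite{Ma6,Ma7} conjectured that after adding a generic potential there is only one minimizing measure, carried by a periodic orbit or a singularity. Our main result is

\begin{MainThm}\label{A}
Let $L$ be a $C^4$ Tonelli Lagrangian on $M$. There are potentials $V:M\to\R$ of arbitrarily small $C^3$ norm such that $L+V$ has a unique minimizing measure, and this measure is supported on a periodic orbit or a singularity.
\end{MainThm}

Let $\mathcal{HP}^k(L)$ be the set of $\phi\in C^k(M,\R)$ for which $\cN(L+\phi)$ is a hyperbolic singularity or a periodic orbit which is hyperbolic in its energy level. Combining theorem~\ref{A} with a theorem of Contreras and Iturriaga \cite{CI} gives Ma\~n\'e's conjecture in the $C^3$ topology:

\begin{MainCor}\label{B}
If $L$ is a $C^4$ Tonelli Lagrangian then $\mathcal{HP}^3(L)$ is open and dense in $C^3(M,\R)$.
\end{MainCor}

The same statement in $C^2(M,\R)$ follows at once. So does the version with cohomology classes:

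\begin{MainCor}\label{C}
For $\phi$ in a residual subset of $C^3(M,\R)$ there is an open and dense set of classes $[\eta]\in H^1(M,\R)$ such that $\cN(L+\phi-\eta)$ is a hyperbolic periodic orbit or singularity.
\end{MainCor}

Contreras \cite{C} proved that a hyperbolic Ma\~n\'e set can be made periodic by a $C^2$ small potential. Together with the generic hyperbolicity theorem of Contreras, Figalli and Rifford \cite{CFR}, this settled the conjecture for surfaces in the $C^2$ topology. In higher dimension Figalli and Rifford \cite{FR} closed Aubry sets by $C^1$ small potentials, and by $C^2$ small ones when a sufficiently regular critical subsolution exists. Comparing the problem with the closing lemma, Massart \cite{Mas} suggested that the conjecture should hold in the $C^2$ topology and fail in $C^k$ for $k>2$. Corollary~\ref{B} shows that it does not fail for $k=3$.

Two limitations should be stated. We need $L\in C^4$, whereas \cite{C} only needs $L\in C^2$. Also our potential is small in $C^{3,\alpha}$ only for a small $\alpha>0$, and we prove nothing for $k\ge4$.

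The $C^2$ topology is natural for the earlier methods. A jump of size $\rho$ between static orbits costs $\rho^2$, which is also the height of a $C^2$ small channel of width $\rho$. A $C^3$ small channel has height $\rho^3$ and cannot pay for such a jump. Thus we do not choose a periodic orbit in advance. We minimize the action plus a concave functional of the measure, and take $V$ to be the derivative of this functional at a minimizer $\mu$.

The functional has two parts. The first is an entropy at all scales. It forces every curve of small action to have almost the same statistics as $\mu$. The second is a normalized Riesz energy. It gives a sign to the transversal derivative of $V$ of a fractional order $p>3$, wherever $\mu$ is not too diffuse. This sign makes the second variation positive, although $V$ is as rough as the effect that it has to produce. We show that if $\mu$ were aperiodic then nearby orbits would separate exponentially, and that this is incompatible with the first property.

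Several ideas come from elsewhere. Perturbing by a supergradient is in the spirit of Stegall's variational principle \cite{St}, and the convexity of power kernels is familiar from McCann \cite{Mc}. Lemma~\ref{var} is Jacobi's substitution; related comparisons of secants with Green bundles appear in Arnaud \cite{Ar} and Zhang \cite{Zh}. Lemma~\ref{sub} plays the role of Wegner's estimate \cite{We}. The cutting of loops in proposition~\ref{loops} is due to Huang, Lian, Ma, Xu and Zhang \cite{HLMXZ}, and is also used in \cite{C}. The count in proposition~\ref{final} was suggested by the observation of Bressaud and Quas \cite{BQ} that a word shorter than all cycles is determined by its set of symbols. For the analogous problem in ergodic optimization see \cite{C16}, and for higher regularity over expanding circle maps see Gao, Shen and Zhang \cite{GSZ}.

Section~\ref{S2} contains the estimates for pseudo-orbits and variations. Section~\ref{S3} constructs $V$ and proves the two properties above. Section~\ref{S4} bounds the frequency with which a segment of orbit can have a cheap substitute. This bound is used in section~\ref{S5} to find closed curves of very small action. In section~\ref{S6} these curves yield exponential separation, and section~\ref{S7} concludes the proofs.

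\section{Preliminaries.}\label{S2}

Embed $M$ smoothly in $\R^N$ and use the induced metric. Balls and distances are Euclidean. Let $\cC$ be the set of {\it closed} probabilities $\nu$ on $TM$, i.e. those with $\int|v|\,d\nu<\infty$ and $\int d\psi\,d\nu=0$ for all $\psi\in C^1(M,\R)$. We use the following results about a $C^2$ Tonelli Lagrangian.

\begin{enumerate}[(K1)]
\item The action $\int L\,d\nu$ has compact sublevels in $\cC$. Its minimum is $-c(L)$, and its minimizers are invariant and supported in $\cA(L)$ \cite{Ma6,Ma7,FS}.
\item The projection $\cA(L)\to M$ is injective with Lipschitz inverse \cite{Mat,Ma7}.
\item There is $u\in C^{1,1}(M,\R)$ with $L+c(L)-du\ge0$. On $\cA(L)$ equality holds and $du=\partial_vL$ \cite{Be}.
\item If $\Gamma\subset\cA(L)$ is a periodic orbit or singularity, add a potential which is positive off $\pi\Gamma$ and equals $\e\,\dist(\cdot,\pi\Gamma)^2$ near $\pi\Gamma$. Then $\Gamma$ becomes hyperbolic and equal to the Ma\~n\'e set. The property that the Ma\~n\'e set is one hyperbolic closed orbit is open in the $C^2$ topology (\cite{CI}, see also \cite[\S1]{C}).
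\end{enumerate}

In the rest of this section $L\in C^4$, $V\in C^3$, $\LL:=L+V+c(L+V)$, and $\mu$ is a minimizing measure for $\LL$. We write measures on $TM$ and their projections with the same letter. Let $K\subset M$ be the projected support of $\mu$. By (K2) the flow on $K$ is generated by a Lipschitz vector field $X$. The orbit of $x\in K$ is written $x(t)$. We assume
\begin{equation}\label{H}\tag{H}
K\text{ contains no periodic orbit and no singularity.}
\end{equation}
By compactness $|x(t)-x(0)|\ge c\min\{|t|,1\}$ for $|t|\le10$. Hence $\mu(B(x,r))\le Cr$. Here and below $c,C>0$ denote constants which may depend on $L,V,\mu$.

With $u$ from (K3) for $L+V$, the {\it cost} of a curve $\zeta$ is $A(\zeta):=\int_\zeta(\LL-du)\ge0$. For $\nu\in\cC$ put $A(\nu):=\int\LL\,d\nu$. Orbits in $K$ have zero cost. All curves will have speed at most $2\max|X|+1$, and closed curves will have period at least 1.

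\subsection*{Chains}
A {\it chain} $z$ is a concatenation of segments of orbits in $K$, with jumps between them. Its {\it defect} is the sum of the sizes of the jumps. Closed chains have period at least 1. A chain is {\it $r$-simple} if $|z(s)-z(t)|>r$ whenever $|s-t|\ge1$, modulo the period if it is closed. By \eqref{H}, closed chains of bounded period have defect bounded away from zero.

\begin{Lemma}\label{smooth}
A chain with small defect on each unit interval can be replaced by a curve with the same time domain, closed if the chain is closed, as follows. If $D_i$ is the sum of the jumps at times within distance $3$ of the $i$-th unit interval, then on this interval the curve is $CD_i$-close to the chain and costs at most $CD_i^2$.
\end{Lemma}

\begin{proof}
Glue the orbits of points $z(t_i)$, $\frac12\le t_{i+1}-t_i\le1$, with a partition of unity in time, and project to $M$. On each unit interval the result is $CD_i$-close in $C^1$ to an orbit in $K$. Expand its cost around that orbit. By the Euler--Lagrange equation the linear term of $\int\LL$ is a boundary term. It cancels the linear term of $u$, by (K3).
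\end{proof}

Fix a large constant $C_*$. A pair $(R,G)$ is {\it free} if all closed chains of period at most $R$ have defect larger than $C_*G$. In that case chains of duration at most $R$ and defect at most $G$ are $\frac12C_*G$-simple. Moreover an orbit needs time $R$ to return to a ball of radius $G$, so such balls have measure at most $CG/R$.

\subsection*{Shadowing}
Fix a small $\e_0>0$. For $x,y\in K$ we say that $y$ {\it shadows} $x$ on an interval $I$ if there is an increasing $C^1$ function $\tau$ such that
$$y(\tau(t))=\exp_{x(t)}\xi(t),\qquad \xi(t)\perp\dot x(t),\qquad f(t):=|\xi(t)|<\e_0\qquad(t\in I).$$
The letter $f$ always has this meaning. If $x,y$ are close, the implicit function theorem gives $\tau$, with $\tau(0)$ small, for as long as $f<\e_0$. Put $\beta:=\dot\tau-1$. Differentiating the orthogonality relation and using that $X$ is Lipschitz gives
\begin{equation}\label{lip}
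|\dot\xi|+|\beta|\le Cf .
\end{equation}
In particular $f\equiv0$ or $f>0$. If $|I|\ge1$ then $\sup_If\le C\|f\|_{L^s(I)}$ for $1\le s\le 4$.

\begin{Lemma}\label{tube}
Let $\rho$ be small and let $z$ be a $C\rho$-simple chain of defect at most $\rho$, with $C$ large. Two orbits which start $\rho$-close shadow each other with $f\le C\rho$ for as long as both stay within distance $\rho$ of $z$.
\end{Lemma}

\begin{proof}
Suppose that $f(t)\le C_1\rho$, where $C_1+2<C$. Take $z(s)$, $z(s')$ within $\rho$ of $x(t)$, $y(\tau(t))$. Simplicity gives $|s-s'|<1$. By Gronwall's inequality $y(\tau(t))$ is within $C'\rho$ of the arc $x([t-1,t+1])$, with $C'$ independent of $C_1$. Therefore $f(t)\le2C'\rho$. If $C_1>2C'$ then $f$ never reaches $C_1\rho$.
\end{proof}

Gronwall's inequality also shows that for a closed chain $z$ of defect at most $\rho$,
\begin{equation}\label{stay}
\mu\{x:\ \dist(x(t),z)>C\rho\text{ for some }t\in[0,T]\}\le(T+1)\,\mu\{\dist(\cdot,z)>\rho\}.
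\end{equation}

\subsection*{Variations}
A {\it variation} along $x(t)$ is a triple $W=(\zeta,\dot\zeta,b)$, where $\zeta$ is a vector field along $x(t)$ and $b$ is a function. If $W$ is small, let $x^W$ be the curve $\exp_{x(t)}\zeta(t)$ traversed with time element $(1+b)\,dt$. In a parallel frame its $\LL$-action is $\int\cL_t(W(t))\,dt$, where the functions $\cL_t$ are uniformly $C^3$ near $0$. The part of $\cL_t$ which comes from $V$ is $(1+b)V(\exp_{x(t)}\zeta)$, and the rest is uniformly $C^4$. Put $\mathcal B:=D^2\cL_t(0)$ and $Q(W):=\int\mathcal B(W,W)\,dt$. If $\zeta$ vanishes at the endpoints then
\begin{equation}\label{second}
A(x^W)=\tfrac12Q(W)+O\big(\textstyle\int|W|^3\big).
\end{equation}
If $y$ shadows $x$, let $w:=(\xi,\dot\xi,\beta)$, so that $x^w$ is the orbit of $y$. A {\it cutoff} is a Lipschitz function with $0\le\vr\le1$ and $|\dot\vr|\le1$. Write $w_\vr:=(\vr\xi,(\vr\xi)^\cdot,\vr\beta)$.

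\begin{Lemma}\label{var}
Let $\mathcal E:=\int_I(\dot\vr^2f^2+f^3)\,dt$.
\begin{enumerate}[(a)]
\item If $\vr$ vanishes at both ends of $I$ then $Q(w_\vr)\le C\mathcal E$.
\item If $\vr$ is $0$ at one end and $1$ at the other, then the curve $x^{w_\vr}$, which joins the two orbits, costs at most $C\mathcal E$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Both orbits minimize the cost with free time, so they are critical. Also $D\cL_t(w)-D\cL_t(0)=\mathcal B(w,\cdot)+O(f^2)$. Hence $\int\mathcal B(w,w_\psi)=O(\int f^3)$ if $\psi$ vanishes at the ends and $\psi,\dot\psi$ are bounded. With $\hat\xi:=(0,\xi,0)$ we have $w_\vr=\vr w+\dot\vr\hat\xi$, and so
$$\mathcal B(w_\vr,w_\vr)=\mathcal B(w,w_{\vr^2})+\dot\vr^2\mathcal B(\hat\xi,\hat\xi),\qquad
\mathcal B(w_\vr,w_{1-\vr})=\mathcal B(w,w_{\vr(1-\vr)})-\dot\vr^2\mathcal B(\hat\xi,\hat\xi).$$
The first identity gives (a). In (b), the curves $x^{w_\vr}$ and $x^{w_{1-\vr}}$ together have the same endpoints as the two orbits. The sum of their costs is
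$$\int\big[\cL_t(w_\vr)+\cL_t(w_{1-\vr})-\cL_t(w)-\cL_t(0)\big]=-\int\mathcal B(w_\vr,w_{1-\vr})+O\Big(\int f^3\Big)\le C\mathcal E,$$
and each cost is non-negative.
\end{proof}

\section{The perturbation.}\label{S3}

Let $\de>0$ be an absolute constant, so small that finitely many strict inequalities between exponents below hold. The constants in $O(\de)$ are absolute. Put
$$p:=3+\de,\qquad q:=3+2\de,\qquad\kappa:=1-\de.$$

\subsection*{The functional}
For $j\ge1$ let $r_j:=2^{-j}$. Let $g_j$ be the Gaussian density on $\R^N$ with covariance $r_j^2\,\mathrm{Id}$, and let $\omega_j(z):=r_j^{100N}(1+|z|)^{-N-1}$. For $\nu\in\cC$ write $\nu_j:=g_j*\nu$ and
$$\mathcal H_j(\nu):=\int_{\R^N}\big[\omega_j\log\omega_j-(\nu_j+\omega_j)\log(\nu_j+\omega_j)\big]\,dz .$$
This is a continuous function of $\nu$, and $|\mathcal H_j|\le Cj$.

Let $\Theta\ge24$ be a constant depending only on $N$ and $\de$, which is fixed after lemma~\ref{band}. Put $\si_j:=\Theta^{-j}$. Take smooth functions $\chi,\tilde\chi:\R^N\to[0,1]$ with $\chi=1$ on $B(0,N)$ and $\tilde\chi=1$ on $B(0,10N)$, supported in $B(0,2N)$ and $B(0,11N)$ respectively. For $z\in\Z^N$ put $\chi_{jz}(y):=\chi(y/\si_j-z)$, and similarly $\tilde\chi_{jz}$. The kernel
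$$\mathcal K(y):=\int_0^1s^{2\de}\exp\Big(-\frac{|y|^2+\Theta^{-2}}{s^2}\Big)\,ds$$
is smooth, positive definite and bounded by 1. Let $\langle\lambda,\lambda'\rangle_j:=\iint\mathcal K\big((y-y')/\si_j\big)\,d\lambda\,d\lambda'$ and
$$\mathcal R_j(\nu):=-\sum_{z\in\Z^N}\frac{\langle\chi_{jz}\nu,\chi_{jz}\nu\rangle_j}{\nu(\tilde\chi_{jz})},\qquad\tfrac00:=0 .$$
The functions $\mathcal R_j$ are continuous and uniformly bounded.

Fix $\e>0$. By (K1) there is $\mu\in\cC$ which minimizes
\begin{equation}\label{func}
\int L\,d\nu+\e\sum_{j\ge1}\big[r_j^q\,\mathcal H_j(\nu)+\si_j^p\,\mathcal R_j(\nu)\big].
\end{equation}
With $\lambda_{jz}:=\chi_{jz}\mu/\mu(\tilde\chi_{jz})$ define
\begin{gather*}
V_j:=-g_j*\log(\mu_j+\omega_j),\\
U_j(x):=\sum_z\Big[\tilde\chi_{jz}(x)\,\langle\lambda_{jz},\lambda_{jz}\rangle_j-2\chi_{jz}(x)\int\mathcal K\Big(\frac{x-y}{\si_j}\Big)\,d\lambda_{jz}(y)\Big],\\
V:=\e\sum_{j\ge1}\big[r_j^q\,V_j+\si_j^p\,U_j\big].
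\end{gather*}
Each $\lambda_{jz}$ has mass at most 1. Thus on $M$, for $k\le4$ and with constants independent of $\mu$ and $\e$,
\begin{equation}\label{der}
|\nabla^kV_j|\le Cj\,r_j^{-k},\qquad|\nabla^kU_j|\le C\si_j^{-k}.
\end{equation}
Since $p,q>3$, it follows that $\|V\|_{C^3}\le C\e$. From now on $V$ and $\mu$ denote these objects.

\begin{Lemma}\label{stab}
The measure $\mu$ is the unique minimizing measure of $L+V$. In particular it is ergodic. For all $\nu\in\cC$, $j\ge1$ and Borel sets $E\subset\R^N$,
\begin{equation}\label{hell}
\big(\nu_j(E)-\mu_j(E)\big)^2\le Cr_j^{-q}A(\nu)\,\big(\nu_j(E)+\mu_j(E)+r_j^{100N}\big).
\end{equation}
If $0<G<\frac12$ and $|\nabla^k\Psi|\le G^{-k}$ on $M$ for $k\le2$, then
\begin{equation}\label{stab2}
|\nu(\Psi)-\mu(\Psi)|^2\le CG^{-q}A(\nu).
\end{equation}
\end{Lemma}

\begin{proof}
By positive definiteness $-\langle a,a\rangle_j/m\le m\langle\lambda,\lambda\rangle_j-2\langle\lambda,a\rangle_j$, with equality if $\lambda=a/m$. Hence $\mathcal R_j(\nu)\le\nu(U_j)$, with equality for $\nu=\mu$. Taylor's formula for $-t\log t$ gives
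$$\mathcal H_j(\nu)-\mathcal H_j(\mu)\le\nu(V_j)-\mu(V_j)-\tfrac12I_j,\qquad I_j:=\int\frac{(\nu_j-\mu_j)^2}{\nu_j+\mu_j+\omega_j}\,dz .$$
Since $\mu$ minimizes \eqref{func}, we obtain $\int(L+V)\,d(\nu-\mu)\ge\frac\e2\sum_jr_j^qI_j$. So $\mu$ is minimizing. Any other minimizing measure has the same projection, and equals $\mu$ by (K2). Cauchy--Schwarz gives \eqref{hell}, and also $\|\nu_j-\mu_j\|_{L^1}^2\le Cr_j^{-q}A(\nu)$.

Extend $\Psi$ to $\R^N$ with comparable bounds, and choose $J$ with $r_J$ comparable to $G$. Write $g_{j-1}=g_j*g_j'$ with $g_j'$ Gaussian. Then
$$\Psi=g_J*\Psi+\sum_{j>J}g_j*(\Psi-g_j'*\Psi),\qquad|\Psi-g_j'*\Psi|\le Cr_j^2G^{-2}.$$
As $q<4$, summing the $L^1$ bounds gives \eqref{stab2}.
\end{proof}

{\it We assume \eqref{H} until the end of proposition~\ref{final}, where we reach a contradiction.}

\begin{Lemma}\label{light}
Let $\gamma$ be a closed curve of period at most $n$, whose cost per unit time is at most $e$. For small $\rho$ put $\Delta:=C(e\rho^{-3-6\de}+\rho^{100N})$. Then
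\begin{enumerate}[(a)]
\item $\mu\{\dist(\cdot,\gamma)>\rho\}\le\Delta$.
\item If $n$ is large, the set of {\rm $\rho$-light} points, i.e. those with $\mu(B(x,\rho))<\rho/(n\log n)$, has measure at most $\Delta$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\nu$ be the closed probability carried by $\gamma$, and take $r_j$ comparable to $\rho^{1+\de}$. The mass of $g_j$ outside $B(0,\rho/16)$ is less than $\rho^{200N}$. By \eqref{hell}, if one of $\nu_j(E)$, $\mu_j(E)$ is at least twice the other, then both are at most $\Delta$. Taking $E=\{\dist(\cdot,\gamma)>\rho/2\}$ gives (a).

For (b) it suffices by (a) to consider light points within $\rho/8$ of $\gamma$. Take a maximal $\rho$-separated family $x_1,\dots,x_m$ of them and let $E=\bigcup B(x_i,\rho/2)$. The speed of $\gamma$ is bounded, so $\nu_j(E)\ge cm\rho/n$. On the other hand $\mu_j(E)\le m\rho/(n\log n)+\rho^{200N}$. Therefore $m\rho/n\le C\Delta$. The balls $B(x_i,\rho)$ cover the points under consideration, and their total measure is at most $m\rho/n$.
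\end{proof}

\subsection*{Fractional convexity}
For a function $U$ on $M$ and $v\in T_xM$ let
$$E_U(x,v):=\Hess U(v,v)-U(\exp_xv)-U(\exp_x(-v))+2U(x).$$
Fix a small $u_0>0$. Below, $x\in K$ and $\mathbf e\in T_xM$ is a unit vector orthogonal to $X(x)$.

\begin{Lemma}\label{band}
There are $c_1,C_1>0$, depending only on $N$ and $\de$, such that for all large $j$, uniformly in $x$ and $\mathbf e$,
$$\si_j^p\int_0^{u_0}E_{U_j}(x,t\mathbf e)\,\frac{dt}{t^{1+p}}\ \ge\ c_1\Theta^{1+\kappa}\,\frac{\mu(B(x,12N\si_{j+1}))}{\mu(B(x,12N\si_j))}-C_1 .$$
\end{Lemma}

\begin{proof}
In this proof the constants do not depend on $\Theta$, $\e$ or $\mu$. Define
$$\cD h:=\int_0^\infty\big[h(t)+h(-t)-2h(0)-t^2h''(0)\big]\,t^{-1-p}\,dt .$$
Since $2<p<4$, we have $\cD(e^{ikt})=c_p|k|^p$ with $c_p>0$.

It is enough to prove the inequality in the limit along any sequence $(j,x,\mathbf e)$ with $j\to\infty$, after passing to a subsequence. Move $x$ to the origin and dilate by $\si_j^{-1}$. The geodesic converges to a line $t\mathbf e$. By \eqref{der} and dominated convergence, the left side converges to $-\cD$ of the limit of $U_j$ on this line.

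The terms of $U_j$ whose lattice point is not in $B(0,12N)$ vanish on the unit ball and have bounded sum, so they contribute $O(1)$. So do the terms with $\tilde\chi_{jz}$. There remain boundedly many terms $2\cD h_z$, where
$$h_z(t)=\chi(t\mathbf e-z)\int\mathcal K(t\mathbf e-y)\,\chi(y-z)\,d\nu_z(y).$$
Here $z$ is the limit position of the lattice point, and $\nu_z$ is the limit on $B(z,10N)$ of the dilated measures $\mu/\mu(\tilde\chi_{jz})$. It has mass at most 1.

Because $\mu$ is invariant and $X$ is Lipschitz, $\nu_z$ is invariant under translations in the limit direction $\hat X$ of $X(x)$. On a cylinder around the support of $\chi(\cdot-z)$ it is therefore the product of Lebesgue measure along $\hat X$ with a measure $\nu_z^\perp$ on $\hat X^\perp$ of bounded mass. For $a\perp\hat X$,
$$\int e^{-\theta^2/s^2}\chi(a+\theta\hat X-z)\,d\theta=\sqrt\pi\,s\,\chi(a-z)+O(s^2).$$
Put $a_1:=a\cdot\mathbf e$ and $b^2:=|a|^2-a_1^2+\Theta^{-2}$. Let $\psi(\alpha):=\cD\big(e^{-(t-\alpha)^2}\big)$, a bounded function. For $s\le1$,
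$$\cD\big(\chi(t\mathbf e-z)\,e^{-(t-a_1)^2/s^2}\big)=\chi(-z)\,s^{-p}\,\psi(a_1/s)+O(s^{1-p}).$$
Indeed, the function $(\chi(t\mathbf e-z)-\chi(-z))e^{-(t-a_1)^2/s^2}$ vanishes at $0$ and its $k$-th derivative is $O((|t|+s)s^{-k})$. Both error terms contribute $O(\int_0^1s^{\de-1}ds)=O(1)$ to $\cD h_z$. Extending the $s$-integral to infinity also costs $O(1)$. Thus
\begin{gather*}
\cD h_z=\sqrt\pi\,\chi(-z)\int\chi(a-z)\,P(a_1,b)\,d\nu_z^\perp(a)+O(1),\\
P(a_1,b):=\int_0^\infty s^{-1-\kappa}e^{-b^2/s^2}\psi(a_1/s)\,ds .
\end{gather*}
Insert $\psi(\alpha)=c\int|k|^pe^{-k^2/4}\cos(k\alpha)\,dk$ and substitute $s=\theta/|k|$. This gives
$$P(a_1,b)=c\int_0^\infty\theta^{p-\kappa}e^{-\theta^2/4}\int_\R|k|^{\kappa-1}e^{-b^2k^2/\theta^2}\cos(ka_1)\,dk\,d\theta .$$
Since $0<\kappa<1$, the Fourier transform of $|k|^{\kappa-1}$ is a positive multiple of $|a_1|^{-\kappa}$. The inner integral is the convolution of this function with a Gaussian of width $\sqrt2\,b/\theta$. Therefore $P(a_1,b)\ge c\,(|a|+\Theta^{-1})^{-\kappa}$.

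It follows that $\cD h_z\ge-C$ for all $z$. For one lattice point $|z|\le N/2$, and then $\chi(\cdot-z)=1$ on $\overline B(0,12N/\Theta)$. For this point
$$\cD h_z+C\ge c\,\Theta^\kappa\,\nu_z^\perp\big(\overline B(0,12N/\Theta)\big)\ge c\,\Theta^{1+\kappa}\,\nu_z\big(\overline B(0,12N/\Theta)\big).$$
The support of the corresponding $\tilde\chi_{jz}$ lies in $B(x,12N\si_j)$, so the last measure is at least the upper limit of the ratio in the statement.
\end{proof}

Fix $\Theta$ so that $c_1\Theta^\de\ge C_1+1$.

\begin{Lemma}\label{frac}
For $0<a<b\le u_0$ let $I(a,b):=\int_a^bE_V(x,t\mathbf e)\,t^{-1-p}dt$. Then $I(a,b)\ge-C(1+\log(b/a))$. If $n$ is large, $b/a=n^{1+3\de}$ and $\mu(B(x,a))\ge a/(2n\log n)$, then $I(a,b)\ge c\log n$.
\end{Lemma}

\begin{proof}
By \eqref{der}, $|E_{U_j}(x,t\mathbf e)|\le C\min\{(t/\si_j)^2,(t/\si_j)^4\}$, and similarly for $V_j$. The terms $V_j$ contribute $O(\sum_jj\,r_j^{q-p})=O(1)$. Summing geometric series, at a total cost $O(1)$ we may discard the $U_j$ with $\si_j\notin[\Theta a,b]$ and integrate the others over $[0,u_0]$. Lemma~\ref{band} then gives
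$$I(a,b)\ge\e\sum_{\Theta a\le\si_j\le b}(c_1t_j-C_1)-C,\qquad t_j:=\Theta^{1+\kappa}\frac{\mu(B(x,12N\si_{j+1}))}{\mu(B(x,12N\si_j))}.$$
The first claim follows. The product of the $t_j$ telescopes. Using $\mu(B(x,r))\le Cr$, under the second hypothesis it is at least $c(b/a)^\kappa/(n\log n)\ge(\Theta b/a)^\de$. So the geometric mean of the $t_j$, and hence their arithmetic mean, is at least $\Theta^\de$. The number of terms is comparable to $\log n$.
\end{proof}

We can now bound the second variation from below. Norms are taken in $L^p(I)$.

\begin{Proposition}\label{conv}
There is $\e_1>0$ with the following property. Let $n$ be large, and suppose that some closed curve of period at most $n$ has cost at most $e$ per unit time. Then there is a Borel function $\mathsf b\ge0$ on $K$ with
$$\int\mathsf b\,d\mu\le n^{3+O(\de)}e+n^{-90}$$
such that the following holds. Let $y$ shadow $x$ on $I$, where $1\le|I|\le n$ and $\int_I\mathsf b(x(t))\,dt\le\e_1$. Let $\vr$ be a cutoff which vanishes at the ends of $I$, with $\|\vr f\|\ge\frac1{100}\|f\|>0$. Then
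$$\int_I(\dot\vr^2f^2+f^3)\,dt\ \ge\ n^{-1-6\de}\,\|f\|^2 .$$
\end{Proposition}

\begin{proof}
Let $W=(\zeta,\dot\zeta,b):=w_\vr/\|f\|$ and $h:=|\zeta|$. By \eqref{lip}, $\sup|W|\le C$ and $\int|W|^4\le C$. Also $\int h^p\ge100^{-p}$. Fix a small constant $s_0$ and let $s_1:=s_0n^{-1-3\de}$. Define
$$\mathsf b:=\sum_\rho(\rho/s_1)^p\,\mathbf 1_{\{\rho\text{-light points}\}},$$
where the sum is over dyadic $\rho\in[s_1/(2n),Cs_1]$. Lemma~\ref{light} gives the bound on its integral.

For $s\le s_0$ add the costs of $x^{sW}$ and $x^{-sW}$. Odd terms cancel. The $C^4$ part of $\cL_t$ leaves a remainder $O(s^4|W|^4)$. The same is true of $sb\,[V(\exp s\zeta)-V(\exp(-s\zeta))]$, because $V\in C^3$. Since costs are non-negative,
$$s^2Q(W)\ge\int_IE_V(x(t),s\zeta(t))\,dt-Cs^4 .$$
Multiply by $s^{-1-p}$ and integrate over $[s_1,s_0]$. This gives
$$Q(W)\int_{s_1}^{s_0}s^{1-p}ds\ \ge\ \int_Ih^p\,I(s_1h,s_0h)\,dt-C,$$
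where $I(\cdot,\cdot)$ is computed at $x(t)$ in the direction of $\zeta(t)$.

Call $t$ bad if $h<1/n$, or if $x(t)$ is $\rho$-light for the dyadic $\rho\in\,]s_1h/2,s_1h]$. The integral of $h^p$ over the bad times is at most $n^{1-p}+2^p\e_1$. By lemma~\ref{frac}, $I(s_1h,s_0h)$ is at least $-C\log n$ at bad times and at least $c\log n$ at the other times. If $\e_1$ is small and $n$ is large, the right side above exceeds 1. Hence $Q(W)\ge s_1^{p-2}\ge n^{-1-5\de}$. Now apply lemma~\ref{var}(a).
\end{proof}

\section{Substitutions.}\label{S4}

A {\it path} is either a curve, or a chain with small jumps and at most two jumps in each unit interval. The cost of such a chain is defined as the sum of the squares of its jumps. For a function $\Psi$ put $\overline\Psi:=\Psi-\mu(\Psi)$. If $\Psi$ is as in \eqref{stab2} and $\zeta$ is a path of duration $T\ge1$, then
\begin{equation}\label{path}
\Big|\int\overline\Psi(\zeta(t))\,dt\Big|\le CG^{-q/2}\sqrt{T\,(A(\zeta)+1)} .
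\end{equation}
For a curve, close it by a geodesic and apply \eqref{stab2}. For a chain, first use lemma~\ref{smooth}. This changes the integral by at most $CG^{-1}\sum D_i\le CG^{-1}\sqrt{TA(\zeta)}$.

A {\it test family at scale $G$} is a finite family of functions $\psi_z$ on $M$ with $|\nabla^k\psi_z|\le CG^{-k}$ for $k\le2$, whose supports have bounded overlap. The {\it signal} of a pair of paths $(\zeta,\zeta')$ is
$$\Big(\sum_z\Big|\int_{\zeta'}\overline\psi_z\,dt-\int_\zeta\overline\psi_z\,dt\Big|^2\Big)^{1/2}.$$
The {\it density} of a family of disjoint segments in $[0,\infty[$ is the upper limit of $1/T$ times the number of them in $[0,T]$.

\begin{Lemma}\label{sub}
Let a path $\zeta$ contain disjoint segments $\zeta_i$ with density at least $\varrho>0$. Let each $\zeta_i$ have a substitute $\zeta_i'$ of duration at most $2/\varrho$. Suppose that replacing any $m\ge0$ of these segments in $\zeta|_{[0,T]}$ gives a path of cost at most $e_0T+\alpha m+C$. If every pair $(\zeta_i,\zeta_i')$ has signal at least $\theta$ for one test family at scale $G$, then
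$$\varrho^2\theta^2\le CG^{-q}(e_0+\varrho\alpha).$$
\end{Lemma}

\begin{proof}
For suitable large $T$ select $\lfloor\varrho T/2\rfloor$ segments in $[0,T]$. Let $\Psi=\sum\pm\psi_z$ with independent random signs. By symmetry and the Paley--Zygmund inequality, each substitution increases $\int\overline\Psi$ by at least $\theta/2$ with probability at least some absolute $c>0$. So for some choice of signs this happens for $c\varrho T/3$ of the segments. Replace those. The new path has duration at most $2T$, and $\int\overline\Psi$ has increased by at least $c\varrho T\theta/6$. Apply \eqref{path} to both paths and let $T\to\infty$.
\end{proof}

\begin{Lemma}\label{sig}
Let $(R,G)$ be free and $G$ small. There is a test family at scale $G$ with the following properties.
\begin{enumerate}[(a)]
\item Let $\zeta,\zeta'$ be chains of duration at most $R/C_*$, where the orbit segments of $\zeta$ have duration at least $1$. If $\zeta$ is not contained in the $G$-neighbourhood of $\zeta'$, the signal is at least $cG$.
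\item Let $y$ shadow $x$ on $I$, where $6\le|I|\le R/C_*$, and let $s\sup f\le G$. Let $\vr$ be the cutoff $\min\{1,\dist(t,\partial I)\}$. Then the signal of $(x|_I,x^{sw_\vr})$ is at least $csG^{-1}\|f\|_{L^2(I)}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We take the union of two families.

(a) Use bump functions equal to 1 on $B(z,G/4)$ and supported in $B(z,G/2)$, with $z$ in a maximal $G/10$-separated subset of $M$. One of them vanishes on $\zeta'$ and has integral at least $cG$ on $\zeta$. Its mean is at most $CG/R$, so subtracting the mean changes the difference by at most $CG/C_*$.

(b) Cover $K$ by the middle thirds of finitely many small coordinate boxes $(t,Y)\in[-l,l]\times\R^{\dim M-1}$ in which the orbits of $K$ are graphs $Y=\gamma_z(t)$. Here $z=\gamma_z(0)$, the $\gamma_z$ are uniformly $C^2$, and $|\gamma_z(t)-\gamma_{z'}(t)|$ is comparable to $|z-z'|$. In each box take a maximal $G$-separated set of values $z$, and the functions
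$$\psi_{z,i}(t,Y):=\chi_0(t)\,\vartheta_i\big((Y-\gamma_z(t))/G\big).$$
Here $\chi_0$ is a bump function, and $\vartheta_i$ has compact support and equals the $i$-th coordinate on a large fixed ball.

Consider a passage of $x$ through a box at a time $t_0$ with $\dist(t_0,\partial I)\ge2$, and choose $z$ within $G$ of it. By simplicity no other passage meets the support of $\psi_{z,i}$. During this passage $x^{sw_\vr}$ is a graph displaced from $x$ by a vector $D(t)$. By \eqref{lip}, $|D|$ is comparable to $sf(t_0)$ and $|\dot D|\le C|D|$, and the two time elements differ by a factor $1+O(sf(t_0))$. Both curves lie where $\vartheta_i$ is linear. Since $l$ is small, for some $i$ the integrals of $\psi_{z,i}$ differ by at least $csf(t_0)/G$.

Different passages through a box use different $z$. Summing squares and using \eqref{lip} near $\partial I$, we get the stated bound for the functions $\psi_{z,i}$ before subtracting their means. The two durations differ by at most $Cs\sqrt R\,\|f\|_{L^2}$, and $\sum\mu(\psi_{z,i})^2\le C/R$. So the means change the signal by at most $Cs\|f\|_{L^2}$, which is negligible.
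\end{proof}

\section{Optimal closed curves.}\label{S5}

Let $a(n)$ be the infimum of the costs of closed curves of period at most $n$. By recurrence and lemma~\ref{smooth}, $a(n)\to0$. Define
$$\omega:=\limsup_{n\to\infty}\frac{\log(1/a(n))}{\log n}\in[0,\infty].$$

\begin{Proposition}\label{omega}
$\omega>2.61$. Consequently there are arbitrarily large $n$ for which some closed curve of period at most $n$ has cost at most $n^{-3.61}$ per unit time.
\end{Proposition}

{\bf Idea of the proof:} A nearly optimal closed curve confines $\mu$, and hence forces many close returns. These returns occur in order along a second segment of the orbit. By lemma~\ref{sub} the two segments cannot drift apart between returns. So we may pass from one to the other slowly, which is cheaper than $\omega$ allows.

\begin{proof}
Suppose that $\omega\le2.61$. Then $a(R)\ge R^{-\omega-\de}$ for large $R$. Also there are closed curves $\gamma$ of arbitrarily large period $n$ with cost at most $n^{-\omega+\de}$.

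{\it Step 1. Returns.} By lemma~\ref{light}(a) there is $\si=n^{-(\omega+1)/3+O(\de)}$ such that the $\si$-neighbourhood of $\gamma$ has measure at least $3/4$. Partition it into at most $Cn/\si$ sets of diameter at most $\si$. In one such set, the points which do not return to it during $[1,R_0]$ have measure at most $C\si/R_0$. Indeed, an orbit spends time at most $C\si$ among these points in any interval of length $R_0$. Taking $R_0=Cn$, the set
$$E:=\{x:\ |x(m)-x|\le\si\text{ for some }m\in[1,R_0]\}$$
has measure at least $1/2$.

In particular $a(R_0)\le C\si^2$, which gives $\omega\ge2-O(\de)$. By lemma~\ref{smooth} the pair $(g,\si)$ is free for some $g=\si^{-2/\omega+O(\de)}$. All these return times exceed $g$, so $g<R_0$.

Take a typical orbit $x(t)$ and a progression $t_0+10\Z$ whose times of visit to $E$ have positive upper density, bounded below by an absolute constant. Choose a return time $m(t)$ for each visit. Divide $[1,R_0]$ into
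$$P=n^{\frac{\omega-2}{3\omega}+O(\de)}$$
intervals of length at most $g$. Keep only the visits whose return time is in one of these intervals, chosen so that they have upper density at least $c/P$.

On these visits $s(t):=t+m(t)$ is increasing. Otherwise there are $t<t'$ with $s(t')\le s(t)$. Then $x|_{[t,t']}$ and $x|_{[s(t'),s(t)]}$ form a closed chain of defect at most $2\si$ and period $m(t)-m(t')\in[10,g]$, which is impossible.

Group the visits into blocks $t_1<\dots<t_k$ of $k$ consecutive ones, and put $s_i:=s(t_i)$. We take
$$k:=\big\lceil n^{\frac{\omega-2}3+0.005}\big\rceil,\qquad S:=CkP=n^{l+O(\de)},\qquad l:=\frac{(\omega-2)(\omega+1)}{3\omega}+0.005<0.287 .$$
The total length of the intervals $[t_1,t_k]\subset[0,T]$ is at most $T$, and that of the corresponding $[s_1,s_k]$ is at most $T+R_0$. So the blocks with $t_k-t_1\le S$ and $s_k-s_1\le S$ have density at least $c/S$. We use only these blocks. Note that $S$ is much smaller than $g$.

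{\it Step 2. The two segments stay close.} Choose $G=S^{-\omega/2+O(\de)}$ so that $(5C_*S,G)$ is free, and let $G':=G/C$ with $C$ large. Then $\si$ is much smaller than $G'$.

Consider first the blocks for which $x|_{[t_1,t_k]}$ is not in the $G'$-neighbourhood of $x|_{[s_1,s_k]}$. The second segment is a substitute for the first, at cost $2\si^2$. If these blocks have density at least $\varrho$, where $\varrho\le1/S$, then lemmas~\ref{sub} and \ref{sig}(a) give $\varrho\le C\si^2G^{-q-2}$. This is $o(1/S)$, because
$$(1+\tfrac52\omega)\cdot0.287<\tfrac23(\omega+1)\qquad\text{for }\omega\le2.61 .$$

For the other blocks apply lemma~\ref{tube} with $z=x|_{[s_1-S,\,s_1+3S]}$. It shows that $y:=x(\cdot+m(t_1))$ shadows $x$ on $I:=[t_1-1,t_k+1]$ with $f\le G$. The points $y(\tau(t_i))$ and $x(s_i)$ lie on $z$ and are $2G$-close. By simplicity they lie on the same unit arc. Hence $f(t_i)\le C\si$ for all $i$.

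With $\vr$ as in lemma~\ref{sig}(b), the curve $x^{w_\vr}$ is a substitute for $x|_I$. It follows an orbit except on the two end intervals, so by lemma~\ref{var}(b) it costs at most $C\si^2$. By lemmas~\ref{sub} and \ref{sig}(b), the blocks with $\int_If^2>n^\de S\si^2G^{2-q}$ have density $o(1/S)$. We conclude that some block satisfies
$$f(t_i)\le C\si\quad(1\le i\le k),\qquad\int_If^2\le\si^2S^{1+\omega/2}n^{O(\de)} .$$

{\it Step 3. Closing.} On this block take the cutoff which decreases from 1 to 0 by the amount $1/k$ on each interval $[t_i,t_i+1]$. By lemma~\ref{var}(b) and \eqref{lip}, the corresponding curve from the orbit of $y$ to that of $x$ costs at most
$$C\frac{\si^2}k+C\Big(\int_If^2\Big)^{3/2}\le n^{-\omega-0.005+O(\de)}+n^{-\omega-1+\frac32(1+\frac\omega2)l+O(\de)} .$$
Since $\frac32\cdot2.305\cdot0.287<0.995$, this is at most $n^{-\omega-0.004}$. The curve starts at a point $x(s)$ with $|s-s_1|\le2$ and ends at $x(t_k+1)$, and $t_k+1<s$. Following the orbit from $t_k+1$ to $s$ closes it at no cost, with period at most $2R_0$. This contradicts $a(2R_0)\ge(2R_0)^{-\omega-\de}$.

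For the last claim, take a closed curve of period $n'$ whose cost tends to zero and is at most $n'^{\,-2.61}$. If $e$ is its cost per unit time then $n:=e^{-1/3.61}\ge n'$. If $e=0$, any large $n$ works.
\end{proof}

\section{Separation of orbits.}\label{S6}

We first obtain growth of the distance between nearby orbits on one large time scale.

\begin{Lemma}\label{grow}
There are arbitrarily large $T_0$, with a Borel set $Y\subset K$ and $\e_2>0$, such that $\mu(Y)>1/2$ and the following holds. If $x\in Y$ and $y$ shadows $x$ on $[0,T_0]$ with $0<f\le\e_2$, then $\osc_{[0,T_0]}\log f\ge T_0^{1/200}$.
\end{Lemma}

\begin{proof}
Take $n$ from proposition~\ref{omega} and $\mathsf b$ from proposition~\ref{conv}. Let $S:=n^{0.602}$, $T_0:=S\lfloor n^{0.006}\rfloor$, $\e_2:=n^{-10}$ and $Y:=\{x:\int_0^{T_0}\mathsf b(x(t))\,dt\le\e_1\}$. Since $T_0\int\mathsf b\,d\mu\le n^{-0.002+O(\de)}$, we have $\mu(Y)>1/2$.

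Divide $[0,T_0]$ into blocks of length $S$. On the union $I$ of three consecutive blocks, let $\vr$ equal 1 on the middle one and decrease linearly to 0 on the other two. By H\"older's inequality
$$\int_I(\dot\vr^2f^2+f^3)\le C\big(S^{-1-2/p}+\e_2S\big)\|f\|^2_{L^p(I)}<n^{-1.003}\|f\|^2_{L^p(I)} .$$
By proposition~\ref{conv}, the $L^p$ norm of $f$ on the middle block is less than $\frac1{100}\|f\|_{L^p(I)}$. So every interior block has a neighbour where the norm is at least 10 times larger. Starting from the central block, the norms then grow by a factor 10 per block up to one end of $[0,T_0]$. Thus $\osc\log f\ge c\,n^{0.006}\ge T_0^{1/200}$.
\end{proof}

Next we show that this growth is rarely undone. An {\it $h$-arch} of $x$ is a compact interval $I$ on which some $y$ shadows $x$ with
$$0<\sup\nolimits_If\le e^{-h},\qquad f|_{\partial I}\le e^{-h}\sup\nolimits_If .$$
By \eqref{lip} its length is at least $ch$. Let $B_h$ be the Borel set of $x\in K$ which have an $h$-arch inside $[0,h^{300}]$.

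\begin{Lemma}\label{arch}
If $h$ is large then $\mu(B_h)\le h^{-300}$.
\end{Lemma}

\begin{proof}
Put $S:=h^{300}$, $R:=h^{302}$ and $G:=e^{-h/100}$. For an arch $I$ of length at most $S$ let $F:=\sup_If$, and let $\vr$ be as in lemma~\ref{sig}(b). Then
\begin{equation}\label{soft}
\int_I(\dot\vr^2f^2+f^3)\le CSe^{-h}F^2 .
\end{equation}

Suppose that $(R,G)$ is free and $\mu(B_h)>1/S$. A typical orbit then has disjoint arches of length at most $S$ with density at least $\varrho:=cS^{-2}$. On each of them use the substitute $x^{sw_\vr}$ with $s:=e^{-h}/F$. By \eqref{second}, lemma~\ref{var}(a) and \eqref{soft}, it costs at most $CSe^{-3h}$. By lemma~\ref{sig}(b) its signal is at least $ce^{-h}/G$. Lemma~\ref{sub} gives $\varrho\le CSG^{2-q}e^{-h}$, which is false for large $h$.

If $(R,G)$ is not free, lemma~\ref{smooth} gives a closed curve of period at most $R$ and cost at most $CG^2$. Apply proposition~\ref{conv} with $n=R$. On an arch $\|\vr f\|\ge\frac12\|f\|\ge cF$, so \eqref{soft} forces $\int_I\mathsf b(x(t))\,dt>\e_1$. Therefore
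$$\mu(B_h)\le CS\int\mathsf b\,d\mu\le CS(R^4G^2+R^{-90})\le1/S.\qedhere$$
\end{proof}

\begin{Proposition}\label{sep}
There is $\lambda>0$ such that for every $C'\ge1$ and $\mu$-almost every $x$, the following holds for all $\ell$ larger than a measurable function of $x$. If $T=C'\ell$ and $y$ shadows $x$ on $[-T,T]$ with $f\le e^{-\ell}$, then $f(0)\le e^{-\lambda T}$.
\end{Proposition}

\begin{proof}
Fix a large $T_0$ from lemma~\ref{grow} and let $h_0:=T_0^{1/200}$. Below, $h$ runs over the powers of 2 larger than $h_0/4$. By lemma~\ref{arch}, Birkhoff's theorem and the Borel--Cantelli lemma, almost every $x$ has the following properties for large $\ell$, as well as their analogues in negative time.
\begin{enumerate}[(i)]
\item The interval $[0,T]$ contains at least $T/(3T_0)$ disjoint windows $[t,t+T_0]$ with $x(t)\in Y$.
\item $\sum_hh\int_{-1}^T\mathbf 1_{B_h}(x(t))\,dt\le CTh_0^{-299}$.
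\item There is no $h$-arch in $[-T,T]$ with $h>\ell/4$.
\end{enumerate}
For (iii) use that $x(-h^2)\notin B_h$ for all large $h$.

We may assume that $f>0$. Let $Z:=\log f\le-\ell$. An {\it excursion above $v$} is a component of $\{Z>v\}$ whose endpoints are at level $v$. Its {\it height} is the maximum of $Z-v$ on it. By (iii) all heights are less than $\ell/2$. So an excursion with height in $[h,2h[$ is an $h$-arch.

The number of disjoint $h$-arches in $[0,T]$ is at most
$$D_h:=\int_{-1}^T\mathbf 1_{B_h}(x(t))\,dt+2Th^{-300},$$
where the second term counts those longer than $h^{300}-1$. Excursions with height in $[h,2h[$ above levels which are congruent modulo $2h$ are disjoint. Let $n(v)$ be the number of excursions above $v$ in $[0,T]$ with height at least $h_0/2$. Then by (ii),
$$\int n(v)\,dv\le\sum_h2hD_h\le CTh_0^{-299}.$$

Let $j(v)$ be the number of windows in (i) on which the range of $Z$ contains $[v,v+h_0/2]$. Lemma~\ref{grow} gives
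$$\int j(v)\,dv\ge\frac{h_0}2\cdot\frac T{3T_0}=\tfrac16Th_0^{-199}.$$
Each such window contains a crossing of $[v,v+h_0/2]$ at one end of a component of $\{Z>v\}\cap[0,T]$. At most two components are not excursions. So $j(v)\le2n(v)+4$, and $j(v)=0$ outside the range of $Z$. For large $h_0$ we obtain $\osc_{[0,T]}Z\ge\lambda T$, where $\lambda:=h_0^{-199}/48$.

Thus $Z$ takes a value at most $-\ell-\lambda T$ on $[0,T]$, and likewise on $[-T,0]$. If $Z(0)>-\lambda T$, then $0$ lies in an excursion of height larger than $\ell$. This is impossible.
\end{proof}

\section{The perturbed minimizer is periodic.}\label{S7}

Proposition~\ref{sep} has two consequences which contradict each other. The first one says that returns are slow.

\begin{Proposition}\label{loops}
There is $J_0$ such that every closed chain of period $n$ has defect at least $\exp(-J_0n^{3/4})$.
\end{Proposition}

\begin{proof}
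For a closed chain $z$ with period $n$ and defect $D$, let $J(z):=n^{-3/4}\log(1/D)$. Suppose that $J(z)$ is large, so that $D$ is small. Put $\rho:=D^{5/8}\le e^{-5J(z)/8}$. We claim that there is a closed chain $z'$ with period at most $(1+C\rho)n$ and $J(z')\ge1.007\,J(z)$. Iterating the claim gives closed chains with bounded period and defect tending to zero. This contradicts \eqref{H}.

If $z$ is not $D^{3/5}$-simple, cut it at a self-approach and keep the shorter part. This is a closed chain of period at most $n/2$ and defect at most $2D^{3/5}$. The claim holds because $0.599\cdot2^{3/4}>1.007$.

Now let $z$ be $D^{3/5}$-simple. Comparing volumes gives $n\le CD^{-3N/5}$. By lemmas~\ref{smooth} and \ref{light}(a),
$$\mu\{\dist(\cdot,z)>\rho\}\le D^{1/10}/n+C\rho^{100N}.$$
Fix, independently of $z$, a set of measure $1/2$ on which proposition~\ref{sep} holds uniformly with $C'=4/\lambda$. Let $T:=C'\log(1/\rho)$. By \eqref{stay} some $x$ in this set stays within $C\rho$ of $z$ during $[-2T,2n+2T]$.

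If $x(t)$ is $C\rho$-close to $z(s)$, then by Gronwall's inequality and simplicity $x(t+\theta)$ is $C\rho$-close to $z(s+\theta+O(\rho))$ for $0\le\theta\le1$, with the same constant $C$. Following $z$ once around, we find $m\in[n/2,(1+C\rho)n]$ with $|x(m)-x(0)|\le C\rho$. By lemma~\ref{tube}, $x(m)$ shadows $x$ on $[-T,T]$ with $f\le C\rho$. Proposition~\ref{sep} gives $f(0)\le(C\rho)^4\le D^2$. So a segment of the orbit of $x$ is a closed chain with period at most $(1+C\rho)n$ and defect at most $D^2$. The claim follows.
\end{proof}

The second consequence is that slow returns leave no room for orbits to branch.

\begin{Proposition}\label{final}
Hypothesis \eqref{H} is false.
\end{Proposition}

\begin{proof}
Take a small disc $\Sigma$ transversal to $X$, with positive flux of $\mu$ and return times at least 10. By Fubini's theorem we can choose $\Sigma$, and a set $\Lambda\subset K\cap\Sigma$ of positive flux, so that proposition~\ref{sep} holds uniformly on $\Lambda$ with $C'=500/\lambda$. Let $\mathsf m$ be the normalized flux on $\Lambda$ and let $\Pi$ be the first return map to $\Lambda$. This map is invertible and preserves $\mathsf m$, and the mean return time is finite. By \eqref{H}, $\mathsf m$ has no atoms.

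Let $d_j:=2^{-2^j}$, and let $\cP_j$ be the nested partitions of $\Sigma$ into dyadic cells of side $d_j$. By Fubini's theorem again, we can translate the grid so that the $\mathsf m$-measures of the $d_j^3$-neighbourhoods of the boundaries of $\cP_{j+1}$ are summable in $j$. Fix a large $j$ and write
$$d:=d_j,\qquad\ell:=\log(1/d),\qquad G:=d^{1/10},\qquad T:=5\ell/\lambda .$$
Call $x,x'\in\Lambda$ {\it forward companions} if they are close and $x'$ shadows $x$ on $[0,T]$ with $f\le d^{1/100}$. Define backward companions in the same way. By proposition~\ref{sep},
\begin{equation}\label{comp}
x,x'\text{ forward and backward companions}\quad\Longrightarrow\quad|x-x'|\le d^4 .
\end{equation}

{\it Step 1.} We claim that there are $R\le\ell^4$, an integer $k$, and a family of $\mathsf N$ cells of $\cP_j$ of total measure at least $1-1/\ell$, such that
\begin{equation}\label{par}
(R,G)\text{ is free},\qquad\log(\mathsf N\ell)\le Ck\ell^{-1/10},\qquad k\ell\le CR\ell^{-1/10}.
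\end{equation}
If $(\ell^4,G)$ is free, take $R=\ell^4$, $k=\lceil\ell^2\rceil$ and all the cells.

Otherwise there is a closed chain $z$ of period at most $\ell^4$ and defect at most $C_*G$. Let $\rho:=G^{1/2}=d^{1/20}$. By lemma~\ref{light}(a) and \eqref{stay}, outside a set of $\mathsf m$-measure $1/\ell$ the orbit of $x\in\Lambda$ stays within $C\rho$ of $z$ during $[-2T,2T]$. Divide $z$ into arcs of duration at most 1. Take a bounded number of times $t_i$, including $0$, which divide $[-T,T]$ into intervals so short that the Gronwall factor on each is at most $d^{-1/50}$. For each $i$ record an arc which is $C\rho$-close to $x(t_i)$. There are at most $\ell^C$ possible records.

Let $x,x'$ have the same record. Then each $x(t_i)$ is $C\rho$-close to $x'(t_i+a_i)$ for some $|a_i|\le2$, and $|x-x'|\le C\rho$. If $f(t_i)\le C\rho$ then $f\le d^{1/100}$ up to the next time $t_{i\pm1}$. There are no returns in time 10, so $x'(\tau(t_{i\pm1}))$ and $x'(t_{i\pm1}+a_{i\pm1})$ lie on the same short arc. Thus again $f(t_{i\pm1})\le C\rho$. By induction $x,x'$ are companions in both directions. By \eqref{comp} each record occurs in a bounded number of cells. So we may take $\mathsf N\le\ell^C$ and $k=\lceil\ell^{1/5}\rceil$. By proposition~\ref{loops} we may take $R=c\,\ell^{4/3}$. This proves \eqref{par}.

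{\it Step 2.} Define a stationary random chain as follows. Choose $x_0$ with law $\mathsf m$. Follow the orbit from $x_i$ to $y_i:=\Pi^{\lceil T\rceil}x_i$. Then choose $x_{i+1}$ with the conditional law of $\mathsf m$ on the cell of $y_i$. Let $A_i$ be the cell of $x_i$. Each step lasts at least $2T$, its mean duration is at most $C\ell$, and the jumps are at most $Cd$.

A {\it block} consists of $k$ consecutive steps. Call it {\it short} if it lasts at most $R/C_*$. By \eqref{par}, a block fails to be short with probability at most $C\ell^{-1/10}$. For each pair of cells $(A,A')$ which are the first and last cells of some short block, fix one such block $Z(A,A')$.

Let $\pi$ be the probability that the first block is short and is not contained in the $G$-neighbourhood of $Z(A_0,A_k)$. By the ergodic theorem, some sample chain contains disjoint blocks of this kind with density at least $\varrho:=\min\{c\pi/(k\ell),1/R\}$. Replacing any of them by the corresponding $Z(A,A')$ gives a chain with jumps at most $Cd$. Apply lemmas~\ref{sub} and \ref{sig}(a) with $e_0=Cd^2$ and $\alpha=0$. They give $\varrho^2G^2\le CG^{-q}d^2$. Hence $\pi\le d^{1/2}$.

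{\it Step 3.} For a cell $A$, let $b(A)$ be the probability that two independent points with law $\mathsf m(\cdot|A)$ are not forward companions. Fix $Z=Z(A',A'')$. Its defect is at most $G$, so it is $\frac12C_*G$-simple. By lemma~\ref{tube}, two points of $A$ whose next steps both lie in the $G$-neighbourhood of $Z$ are forward companions. Therefore, given the past and $A_i=A$, the $i$-th step lies in that neighbourhood with probability at most $\sqrt{1-b(A)}\le e^{-b(A)/2}$.

Put $\mathsf S:=\sum_{i<k}b(A_i)$. By successive conditioning, the expectation of $e^{\mathsf S/2}$ on the event that the whole block lies in the $G$-neighbourhood of $Z$ is at most 1. So this event together with $\mathsf S\ge4\log(\mathsf N\ell)$ has probability at most $(\mathsf N\ell)^{-2}$. Sum over the $\mathsf N^2$ pairs of cells from step 1, and add the exceptional probabilities from steps 1 and 2. We obtain
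$$\operatorname{Prob}\{\mathsf S\ge4\log(\mathsf N\ell)\}\le C\ell^{-1/10}.$$
Since $\mathsf S\le k$, stationarity and \eqref{par} give $\sum_A\mathsf m(A)\,b(A)\le C\ell^{-1/10}$. The chain read backwards is the analogous chain for $\Pi^{-1}$. So the same bound holds for backward companions.

{\it Step 4.} Choose a cell of $\cP_j$ according to $\mathsf m$, and two independent points in it. By step 3 and \eqref{comp}, they are $d_j^4$-close except with probability $C2^{-j/10}$. By the choice of the grid they lie in the same cell of $\cP_{j+1}$, except with a probability which is summable in $j$. This means that
$$\sum_j\int\Big(1-\frac{\mathsf m(\cP_{j+1}(x))}{\mathsf m(\cP_j(x))}\Big)\,d\mathsf m(x)<\infty .$$
For almost every $x$ the product of these ratios is therefore positive. So $\mathsf m(\{x\})>0$, a contradiction.
\end{proof}

\begin{proof}[Proof of theorem~\ref{A}]
The potential $V$ of section~\ref{S3} satisfies $\|V\|_{C^3}\le C\e$. By proposition~\ref{final}, the support of $\mu$ contains a periodic orbit or a singularity. The invariant probability on this orbit has zero cost. By lemma~\ref{stab} it equals $\mu$, the unique minimizing measure.
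\end{proof}

\begin{proof}[Proof of corollary~\ref{B}]
Openness is part of (K4). For density, apply theorem~\ref{A} to $L+\phi$ with $\phi$ smooth. The Euler--Lagrange vector field of $L+\phi+V$ is $C^2$, so the resulting closed orbit projects to an embedded $C^4$ curve or to a point. The potential in (K4) can then be taken as $C^3$ small as we wish.
\end{proof}

\begin{proof}[Proof of corollary~\ref{C}]
Take smooth closed forms $\eta_i$ whose classes are dense in $H^1(M,\R)$. The set $\bigcap_i\mathcal{HP}^3(L-\eta_i)$ is residual. For $\phi$ in this set, the classes with the required property are dense. They form an open set, because the Ma\~n\'e set is upper semicontinuous in the class, and a hyperbolic closed orbit persists on nearby energy levels as an isolated invariant set.
\end{proof}

\end{document}
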